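\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Wy}{\mathcal{W}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\title{Non-vanishing of $\GL_m$ twists of $\GL_{2m+2}$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

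\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_{2m+2}$ over a number field, with $m\geq3$. We prove that $L(\frac12,\pi\times\sigma)\neq0$ for infinitely many cuspidal representations $\sigma$ of $\GL_m$ with central character trivial on the positive reals and conductor prime to a given ideal. The case $m=1$ over $\Q$ is a theorem of Radziwi\l\l{} and Yang.

The proof also covers $m=1,2$ over most number fields. It gives simultaneous non-vanishing, at arbitrary points, for any cusp forms whose degrees add up to at most $2m+2$.
\end{abstract}
\maketitle

Let $F$ be a number field of degree $d$ with ring of adeles $\A$, and embed $\R_+$ diagonally in $F_\infty^\times$. We call a unitary cuspidal representation \emph{normalized} if its central character is trivial on $\R_+$. This rules out moving the central point by a twist with $|\det|^{it}$. The normalized representations of $\GL_1(\A_\Q)$ are the primitive Dirichlet characters. Our $L$-functions do not include their archimedean factors.

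\begin{theorem}\label{thm:nonvanishing}
Let $m\geq3$, let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A)$ with $n\leq 2m+2$, and let $\mathfrak f$ be a non-zero ideal. Then
$$L(\tfrac12,\pi\times\sigma)\neq0$$
for infinitely many normalized cuspidal representations $\sigma$ of $\GL_m(\A)$ of conductor prime to $\mathfrak f$. The same holds for $m=1,2$ provided that
\begin{equation}\label{eq:star}
md\geq2\ \text{ if $F$ has a real place},\qquad md\geq6\ \text{ otherwise}.
\end{equation}
\end{theorem}

Condition \eqref{eq:star} is automatic for $m\geq3$. Nothing is assumed about self-duality, temperedness, the level of $\pi$ or its archimedean type.

For Dirichlet twists, non-vanishing was proved by Rohrlich \cite{Roh89} for $n=2$, by Luo \cite{Luo05} for $n=3$, and by Radziwi\l\l{} and Yang \cite{RY} for $n=4$. Li, Li and Lin \cite{LLL} treat a product of factors of degrees $3$ and $1$. For twists of higher rank, Blomer, Li and Miller \cite{BLM} reached $n=4$, $m=2$. Jana and Nunes \cite{JN} reached total degree $2m$, for a product of factors of degrees $m+1$ and $m-1$ that are unramified and tempered at the finite places of a totally real field. In these last two papers the central character of $\sigma$ is trivial, whereas we let it vary, as it does for Dirichlet twists.

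One expects about $C^{m+1}$ normalized $\sigma$ of conductor at most $C$, and the approximate functional equation has length $C^{n/2}$. So $n=2m+2$ is the same borderline for $\GL_m$ as $n=4$ is for Dirichlet characters. Theorem \ref{thm:nonvanishing} extends the theorem of \cite{RY} along this borderline to every rank, for instance to $\GL_8\times\GL_3$ and $\GL_{12}\times\GL_5$.

One believes that the conclusion holds for all $n$ and $m$, and we do not prove this. We do not reprove the case $m=1$, $F=\Q$, and we obtain no count of the $\sigma$. The central character of $\sigma$ has finite order if $F=\Q$, but it may have infinite order for other fields.

\subsection{Simultaneous non-vanishing}
Theorem \ref{thm:nonvanishing} is a special case of the next result. A \emph{local condition} at a finite place $v$ is either a Bernstein component of $\GL_m(F_v)$ or the set of unramified representations.

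\begin{theorem}\label{thm:main}
Assume \eqref{eq:star}. Let $\pi_1,\dots,\pi_t$ be unitary cuspidal automorphic representations of general linear groups over $F$ whose degrees add up to at most $2m+2$, and let $s_1,\dots,s_t\in\C$. Prescribe local conditions $\mathfrak s_v$ at a finite set $\Sigma$ of finite places. Then there are infinitely many normalized cuspidal $\sigma$ on $\GL_m(\A)$ with $\sigma_v\in\mathfrak s_v$ for $v\in\Sigma$ and
$$L(s_1,\pi_1\times\sigma)\cdots L(s_t,\pi_t\times\sigma)\neq0.$$
\end{theorem}

\begin{corollary}
Assume \eqref{eq:star}. Any two cusp forms on $\GL_{m+1}(\A)$ have infinitely many common normalized twists on $\GL_m(\A)$ with non-zero central values. Given any $2m+2$ complex numbers, there are infinitely many normalized cuspidal $\sigma$ on $\GL_m(\A)$ such that $L(s,\sigma)$ vanishes at none of them.
\end{corollary}

Unlike \cite{RY}, we do not look for a dominant main term. The sum of the $L$-values over $\sigma$, weighted essentially by $\varepsilon(\sigma)^{-m-1}$, is the geometric side of a Kuznetsov formula on $\GL_{m+1}$. In degree $2m+2$ the functional equation preserves the shape of these weights. For $m=1$ this is the reciprocity of \cite{BLM}. Both halves of the approximate functional equation thus become sums over cusp forms $\tau$ on $\GL_{m+1}$.

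As the conductors grow, each $\tau$ contributes a descending series of powers, just as a Maass form contributes poles to Selberg's Kloosterman zeta function \cite{Sel}. The coefficients far down this series contain values of $L(s,\pi\times\tau)$ outside the critical strip. We isolate one such coefficient and show that nothing cancels it. The isolation is in the spirit of \cite{BLZZ}.

\subsection{Notation}
After adding trivial characters to the $\pi_i$ we may assume that
$$\pi:=\boxplus_i\,\pi_i\otimes|\det|^{s_i-1/2}$$
has degree $2k$, where $k=m+1$. We write $L(\pi\times\sigma)$ and $\gamma(\pi\times\sigma)$ for values at $\frac12$, and $\sigma_s=\sigma\otimes|\det|^s$. Put $\kappa=md$, $G=\GL_k$, $H=\GL_m$ and $L=H\times\GL_1$. We identify $(h,c)\in L$ with $c\diag(h,1)\in G$.

A fixed non-trivial character $\psi$ of $F\backslash\A$ defines the usual characters of the upper unipotent groups $N\subset G$ and $N_H\subset H$. Let $\theta$ be the transpose inverse on $H$ followed by conjugation with the antidiagonal matrix of alternating signs. This involution preserves $(N_H,\psi)$. At a finite place, $\oo$, $\varpi$ and $q$ have their usual meaning. The place is \emph{good} if $\pi$ is unramified and $\psi$ has conductor $\oo$ there. Constants may depend on $F$ and $\pi$.

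\section{Organization of the paper and deduction of Theorem \ref{thm:main}}\label{sec:org}

We state three Propositions and deduce Theorem \ref{thm:main} from them. The later sections contain their proofs.

\subsection{Test functions}
Let $\Sc(G_v)$ consist of the smooth functions with $f(ug)=\psi(u)f(g)$ for $u\in N$ and compact support modulo $N$. For an irreducible generic unitary $\tau$ the Bessel distribution is
$$J_\tau(f)=\sum_W\Big(\int_{N\backslash G}fW\Big)\overline{W(1)},\qquad J_{\tau_s}(f)=J_\tau(f|\det|^s),$$
where $W$ runs over an orthonormal basis of the $\overline\psi$-Whittaker model. It is $(N,\psi)$-equivariant under right translation. We use the same notation for $H$ and $L$. The \emph{transfer} of $f$ to $L$ is
$$f^\flat(h,c)=|\det h|^{-1/2}\int_{F_v^m}f\big(c\sm0h1x\big)\overline\psi(x_1)\,dx.$$
Every $\Phi\in\Sc(L_v)$ is the transfer of a \emph{lift} supported on the cell $g_{k1}\neq0$. It suffices to put $f(c\sm0h1x)=|\det h|^{1/2}\Phi(h,c)\eta(x)$ for a fixed suitable $\eta\in C_c^\infty(F_v^m)$. By equivariance $J_\tau(f)$ does not depend on the lift, and we denote it by $J_\tau(\Phi)$.

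At a finite place we call $(f,f')$ a \emph{dual pair} if, for all $c\in F_v^\times$ and all generic unitary $\sigma$,
\begin{equation}\label{eq:dual}
J_{\sigma_s}\big(f'^\flat(\theta\,\cdot,c)\big)=\omega_\sigma(-1)^k\,\omega_\pi(c)^{-1}\,\gamma(\pi\times\sigma_s)\,J_{\sigma_s}\big(f^\flat(\cdot,c)\big)
\end{equation}
as rational functions of $q^{-s}$. We call $f$ \emph{non-degenerate} if its image in the $(N,\psi)$-coinvariants of $\Sc(G_v)$ is non-zero. We call it \emph{cuspidal} if it lies in a sum of supercuspidal components.

\begin{proposition}\label{prop:local}
There are dual pairs in $\Sc(G_v)$ of the following kinds.
\begin{enumerate}
\item[(a)] For any finite $v$ and local condition $\mathfrak s$, a pair such that $f$ is non-degenerate, and $f^\flat(\cdot,c)$ and $f'^\flat(\theta\,\cdot,c)$ pair only with Whittaker functions of representations in $\mathfrak s$.
\item[(b)] For good $v$ with $q>2$, a pair with $f$ cuspidal and a pair with $f'$ cuspidal. In both, $f$ is non-degenerate.
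\item[(c)] Let $v$ be good, let $\tau\not\simeq\tau^*$ be unramified generic unitary, and let $|\Re s|$ be large in terms of $\pi$. Then there are pairs $(f_l,f_l')$, for infinitely many $l\geq1$, such that $f_l$ is right $G(\oo)$-invariant, $J_{\tau_s}(f_l)\neq0$ and $J_{\tau^*_s}(f_l)=0$. On the supports of $f_l$ and $f_l'$ we have $v(\det)=ml+O(1)$ and $v(\det)=-ml+O(1)$ respectively, uniformly in $l$.
\end{enumerate}
\end{proposition}

Enlarge $\Sigma$ so that it contains all finite places that are not good, and also a good place $v_1$ where $\mathfrak s_{v_1}$ is supercuspidal (ramified, if $m=1$). Use (a) at the places of $\Sigma$, and the two pairs of (b) at two further places $v_2,v_3$. Put $S_0=\Sigma\cup\{v_2,v_3\}$. A \emph{datum} is a finite set $S\supset S_0$ of finite places, together with these pairs on $S_0$ and arbitrary dual pairs in $\Sc(G_v)$ on $S\setminus S_0$.

From now on, global $\tau$ are normalized cuspidal representations of $G(\A)$. For $\tau$ unramified outside $S$ put
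$$\Lc_\tau(s)=c_\tau L^S(\pi\times\tau_s)\prod_{v\in S}J_{\tau_{v,s}}(f_v),\qquad \Lc'_\tau(s)=c_\tau L^S(\tilde\pi\times\tau_s)\prod_{v\in S}J_{\tau_{v,s}}(f'_v),$$
and put $\Lc_\tau=\Lc'_\tau=0$ otherwise. The constants $c_\tau=c_{\tau,S}>0$ are fixed in Section \ref{sec:sum}. These functions are entire, because of $v_2$ and $v_3$. Only $\tau$ of bounded level occur.

\subsection{The archimedean places}
Let $\|l\|$ be the norm on $N_H\backslash L_\infty$ induced by the entries of $l$ and $l^{-1}$. Let $\Sc^B$ consist of the smooth $(N_H,\psi)$-equivariant $\Phi$ on $L_\infty$, compactly supported in $c$, such that $\int\|l\|^B|X\Phi(l)|\,dl<\infty$ for all $X\in U(\lf)$. A \emph{seminorm} is a finite sum of such integrals.

A pair $(\Phi,\Phi')$ in $\Sc^B$ is \emph{dual} if it satisfies \eqref{eq:dual}, in place of $(f^\flat,f'^\flat)$, with $s=0$ and with $J_\sigma$ replaced by integration against an arbitrary Whittaker function of $\sigma$. This is required for all generic unitary $\sigma$ with $\gamma(\pi\times\sigma)\neq\infty$. The term $K$-finite refers to the standard maximal compact subgroup of $L_\infty$.

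A \emph{parameter} is an array $\lambda=(\lambda_{\iota,i})$ of complex numbers, indexed by $\iota:F\to\C$ and $1\leq i\leq k$. Let $\Wy=S_k^d$, and let $\Wy\mu_\tau$ be the infinitesimal character of $\tau_\infty$. Write
$$E(\lambda)=\sum_\iota\sum_{i\leq m}\lambda_{\iota,i},\qquad s(\lambda)=\frac1{kd}\sum_\iota\sum_{i\leq k}\lambda_{\iota,i},$$
so that $s(\mu_\tau)=0$. Adding a scalar to a parameter means adding it to each coordinate. Let $\Bc$ be the set of $\beta$ with $\beta_{\iota,i}\in\mathbb Z_{\geq0}$ for $i\leq m$ and $\sum_{i\leq k}\beta_{\iota,i}=0$ for each $\iota$. If $\omega_\pi(c)=\prod\iota(c)^{b_\iota}$ for $c\in F_\infty^\times$ near $1$, define $\lambda'$ by
$$\lambda'_{\iota,i}=-\lambda_{\iota,i}\quad(i\leq m),\qquad \sum_{i\leq k}\lambda'_{\iota,i}=\sum_{i\leq k}\lambda_{\iota,i}+b_\iota.$$

We call $\lambda$ \emph{regular} if the numbers $\Im\lambda_{\iota,1},\dots,\Im\lambda_{\iota,k}$ are distinct for each $\iota$. A unitary representation with regular parameter is induced from unitary characters. Indeed it is an irreducible principal series, and its characters are permuted by $\chi\mapsto\overline\chi^{-1}$, which preserves imaginary parts.

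For regular $\lambda$ with $E(\lambda)=0$ we construct in Section \ref{sec:iso} a functional $J^\lambda_\tau$ on $\Sc^B$, for $B$ large in terms of $\lambda$. It depends only on $\tau_\infty$, and
\begin{equation}\label{eq:support}
J^\lambda_\tau=0\quad\text{unless}\quad\lambda\in\Wy\mu_\tau+s(\lambda)+\Bc .
\end{equation}

\begin{proposition}\label{prop:relation}
Suppose that $L(\pi\times\sigma)=0$ for all normalized cuspidal $\sigma$ that satisfy the local conditions. Let $\lambda$ and $\lambda'$ be regular with $E(\lambda)=0$, and let $B$ be large in terms of $\lambda$. Then for every datum and every $K$-finite dual pair in $\Sc^B$,
\begin{equation}\label{eq:relation}
\sum_\tau\Lc_\tau(s(\lambda))J^\lambda_\tau(\Phi)+\sum_\tau\Lc'_\tau(s(\lambda'))J_\tau^{\lambda'}(\Phi')=0 .
\end{equation}
\end{proposition}

Both sums are finite by \eqref{eq:support}. Fix an archimedean place $v_0$, real if possible. Let $d_0=[F_{v_0}:\R]$ and fix an embedding $\iota_0$ above $v_0$. Let $\alpha\in\Bc$ have the entry $1$ at $(\iota_0,m)$, the entry $-1$ at $(\iota_0,k)$, and zeros elsewhere.

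\begin{proposition}\label{prop:aux}
Assume \eqref{eq:star}. There is a $\tau_0$, unramified outside $S_0$, with $J_{\tau_{0,v,s}}(f_v)\not\equiv0$ for $v\in S_0$, and there is a $\mu\in\Wy\mu_{\tau_0}$ with $\Im\mu_{\iota,i}=\Im\mu_{\bar\iota,i}$, such that for all $j\geq0$ the parameter
$$\lambda_j=\mu+j\alpha+s_j,\qquad s_j=-\frac{E(\mu)+j}{\kappa},$$
has the following properties.
\begin{enumerate}
\item[(i)] Both $\lambda_j$ and $\lambda_j'$ are regular, and $\gamma_\infty(\pi\times\tau_{0,s_j})\neq0,\infty$.
\item[(ii)] For every large $B$ there is a $K$-finite dual pair in $\Sc^B$ with $J^{\lambda_j}_{\tau_0}(\Phi)\neq0$.
\end{enumerate}
\end{proposition}

Note that $E(\lambda_j)=0$ and $s(\lambda_j)=s_j$, and that $b:=s(\lambda_j')-s_j$ does not depend on $j$.

\begin{proof}[Deduction of Theorem \ref{thm:main}]
It is enough to find one $\sigma$, because we can vary the local condition at an extra place. Suppose that there is none. Then \eqref{eq:relation} holds for each $\lambda_j$, with the pair given by (ii).

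For the smallest datum $S=S_0$ we have $\Lc_{\tau_0}(s)\neq0$ when $\Re s$ is large. By the functional equation and (i), the same is true at $s=s_j$ for large $j$. Fix any such $s$ and a bounded set of parameters. Only finitely many $\tau\neq\tau_0$ with parameter in this set have $\Lc_\tau\not\equiv0$. By strong multiplicity one we can assign to each of them its own place outside $S_0$ at which it differs from $\tau_0$. We add a pair from Proposition \ref{prop:local}(c) at that place. The new $f_v$ are spherical, so no new $\tau$ enters the first sum. The removed Euler factors are finite at $s$. We obtain a datum with
\begin{equation}\label{eq:one}
\Lc_{\tau_0}(s)\neq0,\qquad\Lc_\tau(s)=0\ \text{ for all other $\tau$ with parameter in the set}.
\end{equation}
Adding more such pairs at other places preserves \eqref{eq:one}.

\subsection{The case $\kappa>2d_0$}
Here the second sum in \eqref{eq:relation} is empty for large $j$. Indeed, suppose that $\lambda_j'=\mu'+s_j+b+\beta$ with $\mu'\in\Wy\mu_\tau$ and $\beta\in\Bc$. Then $\mu'$ is regular. The coordinates $\mu'_{\iota,m}$ with $\iota\mid v_0$ have equal imaginary parts, so they belong to one unitary character, and their real parts add up to $0$. Summing $\Re\lambda'_{j,\iota,m}$ over $\iota\mid v_0$ gives
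$$-j+\frac{d_0j}{\kappa}\geq-\frac{d_0j}{\kappa}+O(1),$$
which is false for large $j$. With the datum \eqref{eq:one} for $s=s_j$, the left side of \eqref{eq:relation} therefore has exactly one non-zero term. This is a contradiction.

\subsection{The case $\kappa\leq2d_0$}
By \eqref{eq:star}, $\kappa=2$ and $F$ is totally real. Every $\tau_\infty$ occurring in \eqref{eq:relation} is induced from unitary characters. These are determined up to signs by $\Im\lambda_j$ or $\Im\lambda'_j$, which do not depend on $j$. So only finitely many $\tau_\infty$ occur as $j$ varies. Index them by a set $I\ni0$ for the first sum and by a disjoint set $I'$ for the second, with $0$ corresponding to $\tau_{0,\infty}$.

Let $D_i(s)$ be the sum of $\Lc_\tau(s)$, respectively of $\Lc'_\tau(s+b)$, over the $\tau$ of type $i$. Then
\begin{equation}\label{eq:linear}
\sum_{i\in I\cup I'}a_i(j)D_i(s_j)=0,\qquad a_0(j)\neq0,
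\end{equation}
and the $a_i(j)$ do not depend on the datum. Fix a rational prime $p$ lying below no place of $S_0$. We consider only data for which $S$ contains all places above $p$.

By the functional equation $D_i=\gamma_iD_i^*$. Here $\gamma_i$ is an archimedean factor, independent of the datum, and $D^*_i$ is a generalized Dirichlet series converging absolutely in a left half-plane. We claim that the $0$th unit vector $\mathbf e_0$ is not in the span of the vectors $(D_i^*)_i$ over the field of meromorphic functions. Otherwise Cramer's rule expresses $\Delta\mathbf e_0$ as a combination of finitely many such vectors, where $\Delta\neq0$ and the coefficients are polynomials in their entries. Then \eqref{eq:linear} and (i) give $\Delta(s_j)=0$ for all large $j$. But a non-zero Dirichlet series has no zeros far enough to the left. This proves the claim.

The same is then true of the vectors $(D_i)_i$. Hence there are functions $Y_i$, polynomials in the $D_i$ of finitely many data, such that $Y_0\neq0$ and
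$$\sum_{i\in I\cup I'}Y_iD_i=0\quad\text{for every datum}.$$
In a right half-plane each $Y_i$ and $D_i$ is a series $\sum a_xx^{-s}$ over positive rationals $x$ with bounded denominators and bounded $v_p(x)$.

Fix $s$ with $\Re s$ large and $Y_0(s)\neq0$, and take a datum satisfying \eqref{eq:one}. At one place above $p$, of residue degree $r$, use the pair $(f_l,f_l')$ and let $l$ grow. The terms of $Y_iD_i$ have $v_p(x)=rml+O(1)$ for $i\in I$, and $v_p(x)=-rml+O(1)$ for $i\in I'$. For large $l$ this forces $\sum_{i\in I}Y_iD_i=0$. But the value of this sum at $s$ is $Y_0(s)\Lc_{\tau_0}(s)\neq0$.
\end{proof}

\section{Local computations \& proof of Proposition \ref{prop:local}}

Let $v$ be good, and let $\alpha_1,\dots,\alpha_{2k}$ be the Satake parameters of $\pi$. We identify $z\in\C^\times$ with the unramified character that takes the value $z$ at $\varpi$. Let $W_z$ be the spherical $\psi$-Whittaker function on $G$ with $W_z(1)=1$ and Satake parameters $q^{-1/2}z_1,\dots,q^{-1/2}z_k$. For a symmetric function $\Xi$ put
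$$f_\Xi=\oint\Xi(z)W_z\,d\mu(z),\qquad d\mu(z)=\frac1{k!}\prod_{i\neq j}\Big(1-\frac{z_i}{z_j}\Big)\prod_i\frac{dz_i}{2\pi iz_i},$$
where the $z_i$ run over a circle $|z|=R_0>\max|\alpha_a|$. By Shintani's formula, the integral of $f_\Xi$ against the spherical Whittaker function with parameters $t_i$ is $\Xi(q^{1/2}/t_1,\dots,q^{1/2}/t_k)$. If $\Xi$ is a Laurent polynomial then $f_\Xi\in\Sc(G_v)$.

The only other choice we need is $\Xi=\prod_{i,a}(1-\alpha_a/z_i)^{-1}$. It gives the \emph{basic function} $f_\pi$, whose transform at $\tau_s$ is $L(\pi\times\tau_s)$ for $\Re s$ large. If $c$ is a unit then $f_\pi^\flat(h,c)=|\det h|^{-1/2}f_\pi(\diag(h,1))$. This is the basic function on $H$, with transform $L(\pi\times\sigma_s)$.

We use Howe vectors, as in \cite{Bar}. Let $K_r$ be the subgroup of $G$, or of $H$, defined by $g_{ij}-\delta_{ij}\in\varpi^{r(1+2i-2j)}\oo$. It carries the character $\psi(\sum g_{i,i+1})$. Let $\xi_r\in\Sc(H_v)$ be supported on $N_HK_r$ and right $(K_r,\psi)$-equivariant, with $\xi_r(1)=1$. Note that $\xi_r\circ\theta=\xi_r$.

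\begin{lemma}\label{le:transform}
Let $r$ be large in terms of $\Xi$ and $c$. For generic unitary $\sigma$ and large $\Re s$,
$$J_{\sigma_s}(f_\Xi^\flat(\cdot,c))=C_r\,\omega_\sigma(-1)^mJ_\sigma(\xi_r)\,|c|^{k/2}\,I_\Xi(\sigma_s,c),$$
where $C_r$ depends only on $r$ and
$$I_\Xi(\sigma_s,c)=\oint\Xi(z)\prod_i\phi(z_i)\,d\mu(z),\qquad\phi(z)=z^{v(c)}\gamma(\sigma_s\times z)^{-1}.$$
\end{lemma}
\begin{proof}
Let $W^r_z$ be the average of the right translates of $W_z$ against $\overline\psi$ over $N\cap K_r$. By the Iwahori factorization it is also the average over $K_r$, so it is $(K_r,\psi)$-equivariant.

We claim that $W^r_z(\diag(1,h))=\xi_r(h)$. If the left side is non-zero, equivariance under $\sm1x0{1_m}\in K_r$ gives $\psi((xh^{-1})_1)=\psi(x_1)$ for all such $x$. So the first column of $h^{-1}$ is the first column of an element of $K_r\subset H$. Hence $h\in N_H\diag(1,h_1)K_r$ for some $h_1\in\GL_{m-1}$. Repeating the argument gives $h\in N_HK_r$, and the claim follows since $W^r_z(1)=1$.

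The last row is bounded on the support of $f_\Xi$. So for large $r$ the $x$-integral defining $f^\flat_\Xi$ may be taken over those $x$ with $\sm1x0{1_m}\in K_r$. Let $C_r$ be the volume of this lattice. A further average over $N_H\cap K_r$ does not change $J_{\sigma_s}$. We may therefore replace $f_\Xi^\flat(h,c)$ by
$$C_r|c|^{k/2}|\det h|^{-1/2}\oint\Xi(z)(z_1\cdots z_k)^{v(c)}W_z^r\sm0h10\,d\mu(z).$$
Apply the local functional equation for $\GL_k\times\GL_m$ \cite{JPSS} to the right translate of $W_z^r$ by $\sm0{1_m}10$. For every Whittaker function $W$ of $\sigma_s$ it says that
$$\int W_z^r\sm100hW(h)\frac{dh}{|\det h|^{1/2}}=\omega_\sigma(-1)^m\prod_i\gamma(\sigma_s\times z_i)\int W^r_z\sm0h10W(h)\frac{dh}{|\det h|^{1/2}}.$$
The integrals converge absolutely and uniformly in $z$ for large $\Re s$. The left side is $\int\xi_rW$, and the lemma follows.
\end{proof}

By the multiplicativity of $\gamma$-factors,
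\begin{equation}\label{eq:phi}
\phi(z)=\mathrm{const}\cdot z^{e}\prod_{i=1}^{m_0}\frac{1-b_i/(qz)}{1-z/b_i}.
\end{equation}
Here the $q^{1/2}/b_i$, for $i\leq m_0\leq m$, are the unramified characters in the cuspidal support of $\sigma_s$. The integer $e$ is $v(c)$ minus the sum of the conductor exponents of the cuspidal support. For large $\Re s$ the $b_i$ lie outside the contour.

\begin{lemma}\label{le:basic}
The pair $(f_\pi,f_{\tilde\pi})$ satisfies \eqref{eq:dual}. Moreover $J_{\sigma_s}(f^\flat_\pi(\cdot,c))$ is the product of $L(\pi\times\sigma_s)$ and a Laurent polynomial in $q^{-s}$.
\end{lemma}
\begin{proof}
Write $I_\pi$ for $I_\Xi$. By Heine's identity it is the $k\times k$ Toeplitz determinant with the rational symbol $\phi_\pi(z)=\phi(z)\prod_a(1-\alpha_a/z)^{-1}$; compare \cite{Day}.

Suppose that $e<0$. Then $\phi_\pi(z)\prod_i(1-z/b_i)$ is holomorphic outside the contour and is $O(1/z)$ at infinity. Its Laurent coefficients of non-negative index vanish. So the coefficients of the polynomial $\prod_i(1-z/b_i)$, whose degree is less than $k$, give a null vector of the matrix. Thus $I_\pi(\sigma_s,c)=0$. The integer $e$ is the same for $\tilde\sigma$, so both sides of \eqref{eq:dual} vanish.

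Suppose that $e\geq0$ and that the $\alpha_a$ are distinct. The coefficient of $dz_i/z_i$ in the integrand vanishes at $z_i=0$ to order at least $2k-2m>0$. Taking residues at the $\alpha_a$ gives
$$I_\pi(\sigma_s,c)=\sum_{\substack{\mathcal A\subset\{1,\dots,2k\}\\|\mathcal A|=k}}\ \prod_{a\in\mathcal A}\frac{\alpha_a^{v(c)}}{\gamma(\sigma_s\times\alpha_a)}\prod_{a\in\mathcal A,\ a'\notin\mathcal A}\Big(1-\frac{\alpha_{a'}}{\alpha_a}\Big)^{-1}.$$
This is $L(\pi\times\sigma_s)$ times a Laurent polynomial of degree bounded independently of the $\alpha_a$. The last product is unchanged if we invert all the $\alpha_a$ and replace $\mathcal A$ by its complement, which again has $k$ elements. This is where we use that $\pi$ has degree $2k$. Since $\gamma(\sigma_s\times z)\gamma(\tilde\sigma_{-s}\times z^{-1})=\omega_\sigma(-1)$, we get
$$I_{\tilde\pi}(\tilde\sigma_{-s},c)=\omega_\sigma(-1)^k\omega_\pi(c)^{-1}\gamma(\pi\times\sigma_s)I_\pi(\sigma_s,c).$$
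Both conclusions extend to all $\alpha_a$ by continuity of the Laurent polynomials. Now apply Lemma \ref{le:transform}, using $\sigma\circ\theta\simeq\tilde\sigma$ and $\xi_r\circ\theta=\xi_r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
A regular function $\zeta$ on the Bernstein variety acts on $\Sc(H_v)$, with $J_\sigma(\zeta\varphi)=\zeta(\sigma)J_\sigma(\varphi)$ \cite{Ber}. By multiplicativity, on each component $\gamma(\pi\times\cdot)=\zeta_1/\zeta_2$ with non-zero regular functions $\zeta_1,\zeta_2$. For $\Psi\in\Sc(L_v)$, the lifts of
\begin{equation}\label{eq:pair}
\Phi=\zeta_2\Psi,\qquad\Phi'(h,c)=\omega_\pi(c)^{-1}(\zeta_1\Psi)((-1)^k\theta h,c)
\end{equation}
form a dual pair.

(a) Choose a tempered $\sigma\in\mathfrak s$ with $\zeta_2(\sigma)\neq0$. Choose $\varphi$ in the corresponding component of $\Sc(H_v)$ with $J_\sigma(\varphi)\neq0$, and take it spherical if $\mathfrak s$ is the set of unramified representations. Use \eqref{eq:pair} with $\Psi=\varphi\otimes\mathbf 1_{\oo^\times}$. The equivariant functional $f\mapsto J_\sigma(f^\flat(\cdot,1))$ shows that $f$ is non-degenerate.

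(b) Let $I^+$ be the conjugate of the pro-unipotent Iwahori subgroup given by $g_{ij}\in\varpi^{i-j}\oo$ for $i<j$ and $g_{ij}-\delta_{ij}\in\varpi^{i-j+1}\oo$ for $i\geq j$. For $t\in\oo^\times$ it has the affine generic character
$$\chi_t(g)=\psi\Big(\sum_i g_{i,i+1}+t\varpi^{-k-1}g_{k1}\Big).$$
The representation compactly induced from $\chi_t$ is cuspidal, and an irreducible representation contains $\chi_t$ for at most one $t$ modulo $\varpi$ \cite{GR,KL}. Let $f_t(ug)=\psi(u)\chi_t(g)$ on $NI^+$, extended by zero. For $t\not\equiv1$ the function $f_1-f_t$ is cuspidal and supported on $g_{k1}\neq0$. It is non-degenerate, since a unitary $\tau$ that pairs with $f_1$ has $J_\tau(f_1)>0$ and $J_\tau(f_t)=0$.

Multiply $f_1-f_t$ by a highly ramified character of the determinant, and call the result $f_*$. Its transfer lies in finitely many components whose cuspidal supports contain no unramified character. On these components $\gamma(\pi\times\cdot)$ is an invertible regular function, and the same holds on their contragredients. So by \eqref{eq:pair} we can take $f_*$ to be either member of a dual pair. The transfers of the two members correspond under invertible operations that respect $(N_H,\psi)$-coinvariants. Hence both members are non-degenerate.

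(c) Let $\delta(z)=\prod_a(1-z/(q\alpha_a))$. Choose a symmetric Laurent polynomial $\Xi_0$ that vanishes at the point $z$ attached to $\tau_s^*$, but not at the point attached to $\tau_s$. Put $f_l=f_{\Xi_l}$, where
$$\Xi_l=\Xi_0\sum_{j=1}^k\prod_{i\neq j}\frac{z_i^{-l}\delta(z_i)}{1-z_i/z_j}=\Xi_0\prod_i z_i^{-l}\delta(z_i)\cdot\sum_j\frac{z_j^{l+m}}{\delta(z_j)\prod_{i\neq j}(z_j-z_i)}.$$
This is a symmetric Laurent polynomial with terms of degree $-ml+O(1)$, which gives the support of $f_l$. At the point attached to $\tau_s$ we have $|z_i|=q^{\Re s+O(1)}$, so $\delta(z_i)\neq0$. The last sum is the sum of the residues of $x^{l+m}/(\delta(x)\prod_i(x-z_i))$ at the $z_i$. It cannot vanish for $k$ consecutive $l$, because $x^l,\dots,x^{l+m}$ span $\C[x]/\prod_i(x-z_i)$.

It remains to construct $f_l'$. By symmetry we may keep only the term $j=k$ in $I_{\Xi_l}$. Write $z_0$ for $z_k$. Then the integrand is
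$$\frac{\Xi_0\,\phi(z_0)}{m!}\prod_{i=1}^m z_i^{-l}\delta(z_i)\phi(z_i)\Big(1-\frac{z_0}{z_i}\Big)\prod_{1\leq i\neq j\leq m}\Big(1-\frac{z_i}{z_j}\Big).$$
By \eqref{eq:phi}, the $z_0$-integral vanishes once $e$ exceeds a bound depending only on $\Xi_0$. For smaller $e$ and large $l$ we move $z_1,\dots,z_m$ to infinity. We may assume by continuity that the $b_i$ are distinct. The last product forces the residues to be taken at $m$ different points $b_i$. So the integral vanishes unless $m_0=m$. In that case $e=v(c)$, and the integral equals $R_e(b)\prod_ib_i^{-l}\delta(b_i)$, where
$$R_e(b)=\prod_ib_i^e\prod_{i,j}\Big(1-\frac{b_j}{qb_i}\Big)\oint\Xi_0(z_0,b)\,z_0^e\prod_i\Big(1-\frac{b_i}{qz_0}\Big)\frac{dz_0}{2\pi iz_0}.$$
The symmetric Laurent polynomial $R_e$ does not depend on $l$, and it is zero for all but finitely many $e$. The denominator of $\gamma(\pi\times\cdot)$ on this component is $\prod_i\delta(b_i)$. Hence $\zeta_c=\gamma(\pi\times\cdot)I_{\Xi_l}(\cdot,c)$ is regular. By Lemma \ref{le:transform} we may take for $f_l'$ the lift of
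$$C_r|c|^{k/2}\omega_\pi(c)^{-1}(\zeta_c\xi_r)(\theta h).$$
The terms of $\zeta_c$ have degree $-ml+O(1)$ in the $b_i$, so they shift $v(\det)$ by $ml+O(1)$. Composing with $\theta$ changes the sign.
\end{proof}

\section{A summation formula}\label{sec:sum}

Fix a datum. For $\Phi\in\Sc^B$ let $f$ be the function on $G(\A)$ whose components are the lift of $\Phi$, the $f_v$ for $v\in S$, and $f_\pi$ elsewhere. Put
$$\mathcal K(\Phi)=\int_{N(F)\backslash N(\A)}\ \sum_{\gamma\in N(F)\backslash G(F)}f(\gamma u)\overline\psi(u)\,du .$$
Define $\mathcal K'$ in the same way from the $f_v'$ and $f_{\tilde\pi}$. For $y,Q\in\R_+$ put $\Phi_{y,Q}(h,c)=\Phi(h/y,c/Q)$ and $\Phi_y=\Phi_{y,1}$. We abbreviate $J_{\tau_\infty}$ to $J_\tau$.

\begin{lemma}\label{le:kuz}
There is a constant $B_0=B_0(F,m)>0$ with the following property. Let $A$ be large, and let $B,C$ be large in terms of $A$, independently of the datum. There are a seminorm $\nu$ and numbers $w_\tau\geq0$ with $\sum w_\tau<\infty$ such that
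\begin{equation}\label{eq:bound}
|\Lc_\tau(s)J_\tau(\Phi_y)|\leq w_\tau(1+|s|)^Cy^{-B_0}\nu(\Phi)\qquad(|\Re s|\leq A,\ 0<y\leq1).
\end{equation}
Also $J_\tau(\Phi_y)\ll_\tau y^{-B_0}\nu(\Phi)$ for every $\tau$ and $y\leq1$. With $X=Q^{kd}$ we have, on any vertical line in this strip,
\begin{equation}\label{eq:kuz}
\mathcal K(\Phi_{y,Q})=\sum_\tau\int(Xy^\kappa)^s\Lc_\tau(s)J_\tau\big((\Phi|\det|^s)_y\big)\frac{ds}{2\pi i}.
\end{equation}
The same holds for $\mathcal K'$ and $\Lc'_\tau$.
\end{lemma}
\begin{proof}
In the coordinates $(h,c,x)$ on the cell, a derivative of the lift of $\Phi$ is a finite sum of functions $|\det h|^{1/2}\Phi_1(h,c)\eta_1(x)$. Here $\eta_1\in C_c^\infty$, and $\Phi_1$ is a derivative of $\Phi$ times a polynomial in the last row of $h$. So $f|\det|^A$ has as many integrable derivatives as we wish when $B$ is large. The Poincar\'e series therefore converges absolutely and locally uniformly, and it is cuspidal because of $v_2$.

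Spectral expansion and Mellin inversion along $\R_+$ express $\mathcal K(\Phi)$ through the sums
$$\sum_{\varphi}\Big(\int_{N(\A)\backslash G(\A)} fW_\varphi|\det|^s\Big)\overline{W_\varphi(1)},\qquad\Re s=A,$$
over orthonormal bases of the $\tau$. By uniqueness of Whittaker models such a sum factors as $\Lc_\tau(s)J_\tau(\Phi|\det|^s)$. This defines $c_\tau$, into which we absorb the normalization of measures.

Choose the $\varphi$ of the relevant level to be eigenfunctions of $1-\sum X_i^2$, with eigenvalues $\Lambda_\varphi$, where $(X_i)$ is an orthonormal basis of the Lie algebra. There is a $C_0=C_0(F,m)$ with
$$W_\varphi(g)\ll\Lambda_\varphi^{C_0}\|g\|^{C_0},\qquad|\mu_\tau|\ll\Lambda_\varphi^{C_0},\qquad\sum_\varphi\Lambda_\varphi^{-C_0}<\infty.$$
Integration by parts saves any power of $\Lambda_\varphi$. When applied to $\Phi_y$, the derivatives produce only non-negative powers of $y$. So the loss $y^{-B_0}$ does not depend on their number. The convexity bound gives $L^S(\pi\times\tau_s)\ll((1+|s|)(1+|\mu_\tau|))^{C}$. This proves \eqref{eq:bound}. The same argument, with any finite test functions that detect $\tau$, gives the bound for a single $\tau$.

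Finally, $J_\tau$ annihilates derivatives along the central $\R_+$. Hence
\begin{equation}\label{eq:decay}
sJ_\tau(\Phi|\det|^s)=J_\tau(\Phi_1|\det|^s),
\end{equation}
where $\Phi_1$ is a constant times that derivative of $\Phi$. This gives rapid decay in $\Im s$ and allows us to move the contour. Replacing $\Phi$ by $\Phi_{y,Q}$ gives \eqref{eq:kuz}.
\end{proof}

\begin{lemma}\label{le:afe}
Let $(\Phi,\Phi')$ be a dual pair in $\Sc^B$ with $B$ large. Under the hypothesis of Proposition \ref{prop:relation} we have, for all $Q>0$,
$$\int_0^1\mathcal K(\Phi_{y,Q})\frac{dy}y+\omega_\pi(Q)^{-1}\int_0^1\mathcal K'(\Phi'_{y,Q})\frac{dy}y=0 .$$
\end{lemma}
\begin{proof}
Only $\gamma$ with $\gamma_{k1}\neq0$ contribute to $\mathcal K$. Modulo $N(F)$ these are the matrices $c\sm0h1x$ with $c\in F^\times$, $h\in N_H(F)\backslash H(F)$ and $x\in F^m$. Unfolding the sum over $x$ gives
$$\mathcal K(\Phi)=\sum_{c\in F^\times}\int_{N_H(F)\backslash N_H(\A)}\ \sum_{h\in N_H(F)\backslash H(F)}f^\flat(hu,c)\overline\psi(u)\,du.$$
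The sum over $c$ is finite, since $c$ is bounded at every place and integral outside $S$.

Expand each term on $H$ as in Lemma \ref{le:kuz}. By Proposition \ref{prop:local}(a) and the choice of $v_1$, only cuspidal $\sigma$ satisfying the local conditions occur, and their $L$-functions are entire. By Lemma \ref{le:basic} the integrand for $\sigma$ is $L^S(\pi\times\sigma_s)$ times local factors without poles. We move the contour to $\Re s=0$ and do the same for $\mathcal K'(\Phi')$.

Now compare the term $\sigma_s$ of the first expansion with the term $\sigma_s\circ\theta$ of the second. Relation \eqref{eq:dual} holds at every place. The characters $\omega_\sigma(-1)^k$ and $\omega_\pi(c)$ have product $1$ over all places. So the two terms agree, by the global functional equation. Hence $\mathcal K(\Phi)=\mathcal K'(\Phi')$. The pair $(\Phi_{y,Q},\omega_\pi(Q)^{-1}\Phi'_{1/y,Q})$ is also dual, and therefore
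$$\mathcal K(\Phi_{y,Q})=\omega_\pi(Q)^{-1}\mathcal K'(\Phi'_{1/y,Q}).$$

In the expansion on $H$, the variable $y$ enters only through the factor $y^{\kappa s}$. So $\int_0^\infty\mathcal K(\Phi_{y,Q})\,dy/y$ converges, and it is an absolutely convergent combination of the values $L^S(\pi\times\sigma)$. These vanish by hypothesis. Splitting the integral at $y=1$ gives the claim.
\end{proof}

\section{Proposition \ref{prop:relation}: Isolating one coefficient}\label{sec:iso}

All Lie algebras are complexified. We identify the centre $Z(\lf)$ of $U(\lf)$ with the polynomials in $\lambda$ that are symmetric in $\lambda_{\iota,1},\dots,\lambda_{\iota,m}$ for each $\iota$. The convention is that a distribution $J$ with infinitesimal character $\lambda$ satisfies $J(P\Phi)=P(\lambda)J(\Phi)$.

Let $Z\subset Z(\lf)$ consist of the polynomials invariant under adding scalars to $\lambda$. Its elements commute with multiplication by $|\det|^s$. Fix a finite-dimensional space $\mathcal D$ that generates the algebra of $\Wy$-invariant elements of $Z$.

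Let $\qq=\lf+\uu$ be the standard parabolic subalgebra of type $(m,1)$. The weights of the symmetric power $S^j\uu$ are the $\beta\in\Bc$ with $E(\beta)=j$. We let $\lf$ act on $\Phi$ by right derivatives, and $Y\in\uu$ by multiplication with $d\psi(lYl^{-1})$. The latter is a linear form in the last row of $h$. This defines an action of $U(\qq)$, and
\begin{equation}\label{eq:gain}
Y(\Phi_y)=y\,(Y\Phi)_y\qquad(Y\in\uu).
\end{equation}
The next lemma combines ideas of Casselman--Osborne \cite{CO} and Kostant \cite{Kos}. What matters is its uniformity in $\tau$.

\begin{lemma}\label{le:algebra}
For an integer $A\geq1$ and $D\in\mathcal D$ put
$$p_D(t)=\prod_{\beta\in\Bc,\ E(\beta)<A}\big(t-D(\lambda-\beta)\big)\in Z[t].$$
There is a $\Theta_D\in\uu^AU(\qq)$, independent of $\tau$, such that
$$J_\tau\big(p_D(D(\mu_\tau))\Phi\big)=J_\tau(\Theta_D\Phi).$$
\end{lemma}
\begin{proof}
Let $f$ lift $\Phi$. The function $g\mapsto\int f(g\sm0{1_m}1x)\overline\psi(x_1)\,dx$ restricts to $|\det h|^{1/2}\Phi$ on $L$. It transforms by $\psi$ on the left under $\uu$, and by a character on the right under the opposite nilradical $\bar\uu$. A central element of $U(\mathfrak g)$ is the sum of its Harish-Chandra projection to $Z(\lf)$ and of terms in $\uu U(\qq)U(\bar\uu)$. Hence $(Df)^\flat=D^\flat\Phi$ for some $D^\flat\in D+\uu U(\qq)$, and
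$$J_\tau(D^\flat\Phi)=D(\mu_\tau)J_\tau(\Phi).$$
Write $p_D(t)=\sum t^iP_i$ and put $\Theta_D=\sum(D^\flat)^iP_i$. It remains to show that $\Theta_D\in\uu^AU(\qq)$.

Left multiplication by $D^\flat$ commutes with right multiplication by $Z$. It acts on $\uu^jU(\qq)/\uu^{j+1}U(\qq)=S^j\uu\otimes U(\lf)$ as $D$ acts on a tensor product. Let $V$ be a finite-dimensional irreducible $\lf$-module on which each $P\in Z(\lf)$ acts by $P(\lambda)$. Then $D$ is diagonalizable on $S^j\uu\otimes V$, with eigenvalues among the $D(\lambda-\beta)$ for $E(\beta)=j$. Such modules separate the elements of $U(\lf)$. So the factors of $p_D$ with $E(\beta)=j$ annihilate the $j$th quotient. Taking the product over $j<A$ and applying it to $1$ finishes the proof.
\end{proof}

\begin{lemma}\label{le:asymp}
Let $\lambda$ be regular with $E(\lambda)=0$. Put $\rho=-\kappa s(\lambda)$, let $A>B_0+\Re\rho$, and let $B$ be large in terms of $A$. There are functionals $J_\tau^{(\lambda)}$ on $\Sc^B$, depending only on $\tau_\infty$, with the following properties. For every finite set of $\tau$ there is a $P\in Z$ with $P(\lambda)=1$ such that
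\begin{equation}\label{eq:asymp}
J_\tau((P\Phi)_y)=y^\rho J_\tau^{(\lambda)}(\Phi)+O\big(y^{A-B_0}\nu(\Phi)\big)\qquad(0<y\leq1)
\end{equation}
for these $\tau$ and some seminorm $\nu$. The functional
$$J^\lambda_\tau(\Phi):=J_\tau^{(\lambda)}(\Phi|\det|^{s(\lambda)})$$
has infinitesimal character $\lambda$ and satisfies \eqref{eq:support}.
\end{lemma}
\begin{proof}
Let $\mathfrak i\subset Z$ be the ideal generated by the $p_D(D(\mu_\tau))$ for $D\in\mathcal D$. By Lemmas \ref{le:kuz} and \ref{le:algebra} and by \eqref{eq:gain},
$$J_\tau((P_1\Phi)_y)\ll y^{A-B_0}\nu(\Phi)\qquad(P_1\in\mathfrak i).$$
We work with parameters modulo scalars. Taking $D$ generic shows that the zeros of $\mathfrak i$ form a finite subset of $\Wy\mu_\tau+\Bc$.

If $\lambda$ is a zero, it is a simple one. Indeed $\lambda-\beta\in\Wy\mu_\tau$ for only one $\beta$, because $\beta$ is real and $\lambda$ is regular. For generic $D$ the other factors of $p_D$ do not vanish at $\lambda$. The differentials of the functions $D(\cdot-\beta)$ span the cotangent space, since $\mu_\tau$ is regular.

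By the Chinese remainder theorem there is therefore a $P$ with $P(\lambda)=1$ and $P\cdot(P_1-P_1(\lambda))\in\mathfrak i$ for all $P_1\in Z$. We take $P\in\mathfrak i$ if $\lambda$ is not a zero. A product of such polynomials works for finitely many $\tau$ at once.

The operator $y\partial_y$ acts on $J_\tau(\Phi_y)$ through the element $E-\kappa s(\cdot)$ of $Z$, whose value at $\lambda$ is $\rho$. Thus
$$(y\partial_y-\rho)J_\tau((P\Phi)_y)\ll y^{A-B_0}\nu(\Phi).$$
Integrating gives \eqref{eq:asymp}, with $J_\tau^{(\lambda)}(\Phi)=\lim_{y\to0}y^{-\rho}J_\tau((P\Phi)_y)$. Two choices of $P$ differ by an element of $\mathfrak i$, and a choice for a larger $A$ also serves for a smaller one. So the limit depends on neither. The remaining claims follow from the choice of $P$ and the invariance of $J_\tau$ under $\R_+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relation}]
Put $s_0=s(\lambda)$ and $s_0'=s(\lambda')$, so that $\omega_\pi(Q)=X^{s_0'-s_0}$. Fix a large integer
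$$A\geq B_0+\kappa(|\Re s_0|+|\Re s_0'|+1).$$
The required size of $B$ will depend only on $A$.

Write $\Phi''(h,c)=\omega_\pi(c)\Phi'(\theta h,c)$. Duality is preserved if we apply the same right convolution, or the same element of $Z(\lf)$, to $\Phi$ and $\Phi''$. By the definition of $\lambda'$, the functional $\Phi''\mapsto J_\tau^{\lambda'}(\Phi')$ has infinitesimal character $\lambda$.

Let $\epsilon$ be the idempotent of a finite set of $K$-types that fixes $\Phi$ and $\Phi''$. The $(N_H,\psi)$-equivariant distributions with infinitesimal character $\lambda$ and these $K$-types form a finite-dimensional space \cite[\S3.7]{Wal}. If $\vartheta_0\in C_c^\infty(L_\infty)$ is close enough to the Dirac mass, then $\vartheta=\epsilon*\vartheta_0*\epsilon$ acts invertibly on this space.

Let $(\Phi_M,\Phi'_M)$ be the pair obtained by convolving $\Phi$ and $\Phi''$ with $\vartheta$ a total of $M$ times. Let $\Lambda_M$ be the left side of \eqref{eq:relation} for this pair. The sequence $\Lambda_M$ satisfies a linear recurrence whose characteristic roots are non-zero. So to prove $\Lambda_0=0$ it suffices to show that
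\begin{equation}\label{eq:goal}
|\Lambda_M|^{1/M}\to0.
\end{equation}

Let $R\geq1$. Call $\tau$ \emph{far} if $|D(\mu_\tau)|>R$ for some $D$ in a fixed basis of $\mathcal D$, and \emph{near} otherwise. Only finitely many near $\tau$ occur. Lemma \ref{le:asymp}, applied to $\lambda$ and to $\lambda'$, gives two polynomials for them. Transport the second from $\Phi'$ to $\Phi''$, and let $P$ be the product of the two. Then $P(\lambda)=1$. We apply Lemma \ref{le:afe} to the pair with first member $\Psi=P\Phi_M$ and insert \eqref{eq:kuz}. We describe the first integral, since the second is treated in the same way. Implied constants may depend on $R$, but the constant $C_1$ below does not.

\subsection{The far forms}
Let $t=D(\mu_\tau)$ with $|t|>R$, and write $p_D(t)=t^T+P_1t^{T-1}+\dots+P_T$. Lemma \ref{le:algebra} says that
$$J_\tau(\,\cdot\,)=t^{-T}J_\tau(\Theta_D\,\cdot\,)-\sum_{i=1}^Tt^{-i}J_\tau(P_i\,\cdot\,).$$
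Iterate this identity $M$ times in the last sum. Each resulting term contains at most $M$ factors $P_i$, together with either $\Theta_D$ or a coefficient of size at most $R^{-M}$.

The $P_i$ are central, so we can put each of them on a different factor $\vartheta$ of $\Phi_M$. Any seminorm of the result is then $O(C_1^M)$, with $C_1$ depending only on $A$, $B$ and $\vartheta$. We enlarge $C_1$ to account for the number of terms. By \eqref{eq:bound}, \eqref{eq:decay} and \eqref{eq:gain},
$$\sum_{\tau\text{ far}}\big|\Lc_\tau(s)J_\tau((\Psi|\det|^s)_y)\big|\ll\frac{C_1^M}{(1+|s|)^2}\big(y^{A-B_0}+R^{-M}y^{-B_0}\big).$$
Take $\Re s=A$ when $Xy^\kappa\leq1$ and $\Re s=-A$ otherwise. After integration over $y$, the far forms contribute
$$\ll C_1^M\big(X^{(B_0-A)/\kappa}+R^{-M}X^{B_0/\kappa}\big)\qquad(X\geq1).$$

\subsection{The near forms}
Here we use \eqref{eq:asymp}. Its error term is holomorphic in $s$, and it contributes $O(C_1^MX^{(B_0-A)/\kappa})$ as above. In the main term we integrate over $y$ with $\Re s=A$, and then move the contour to $\Re s=-A$. This gives
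$$\int_{(A)}\frac{X^s\Lc_\tau(s)J_\tau^{(\lambda)}(\Psi|\det|^s)}{\kappa(s-s_0)}\frac{ds}{2\pi i}=\frac{X^{s_0}}\kappa\Lc_\tau(s_0)J^\lambda_\tau(\Phi_M)+O(C_1^MX^{-A}).$$

Add the two integrals of Lemma \ref{le:afe} and divide by $X^{s_0}$. By the choice of $A$,
$$\Lambda_M\ll_RC_1^M\big(X^{-1}+R^{-M}X^A\big).$$
The choice $X=R^{M/(A+1)}$ gives $\limsup|\Lambda_M|^{1/M}\leq C_1R^{-1/(A+1)}$. Since $R$ is arbitrary, \eqref{eq:goal} follows.
\end{proof}

\section{Proposition \ref{prop:aux}: The auxiliary cusp form}

\subsection{Construction of $\tau_0$}
We use the familiar method of globalizing by Poincar\'e series. Let $v\in S_0$, and let $K_v$ be a compact open subgroup fixing $f_v$. By \cite[Proposition 2.3]{LM} there is a compact open $N_v\subset N(F_v)$, depending only on $K_v$, with the following property. For a $K_v$-fixed vector $x$ in an irreducible unitary representation, $\int_{N_v}\langle ux,x\rangle\overline\psi(u)\,du$ depends only on the image of $x$ in the $(N,\psi)$-coinvariants. This integral is a positive multiple of the squared norm of the $\overline\psi$-average of $x$ over $N_v$. So that average vanishes whenever the Whittaker functional vanishes on $x$.

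Let $f_v^\sharp$ be the same average of $f_v$. It is non-zero because $f_v$ is non-degenerate. Apply the preceding remark to $x=\sum_W(\int f_vW)\overline W$. It shows that $J_{\tau_v}(f_v)\neq0$ whenever $f_v^\sharp$ pairs non-trivially with the Whittaker model of $\tau_v$.

Form the Poincar\'e series of $\varphi\otimes\bigotimes f^\sharp_v$. Here we take the spherical function supported on $NG(\oo)$ at finite places outside $S_0$, and $\varphi$ is supported in $N(F_\infty)V$ for a small neighbourhood $V$ of $1$. The series is cuspidal.

Unfolding its norm gives a sum over $\gamma\in N(F)\backslash G(F)$ lying in $N(\A)(VV^{-1}\times\Omega)N(\A)$, with $\Omega$ a fixed compact set. The entry $\gamma_{k1}$ is bi-$N$-invariant. It lies in a fixed fractional ideal and is small at infinity, so it is $0$. Then $\gamma_{k2}$ is bi-$N$-invariant, and we continue along the row. The last row is thus $(0,\dots,0,1)$, and by induction $\gamma\in N(F)$. So the norm of the series is a constant times $\|\varphi\|_2$.

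Let $\zeta$ be a real parameter with $\zeta_{\iota,i}=\zeta_{\bar\iota,i}$. Let $\chi_T$ be a unitary character of the diagonal torus with differential $-iT\zeta$. In the coordinates $ut\bar u$ near $1$, with $\bar u$ lower unipotent, take $\varphi=\psi(u)\chi_T(t)\varphi_0(t,\bar u)$ for a fixed bump function $\varphi_0$. For each homogeneous $\Wy$-invariant polynomial $D$ we have
$$\|(D-D(iT\zeta))\varphi\|_2\ll T^{\deg D-1}\|\varphi\|_2.$$
The Poincar\'e series satisfies the same bounds. Apply the spectral theorem to a set of generators $D$. We find a unitary cuspidal $\tau_0$ that pairs non-trivially with the series and has parameter $iT\zeta+o(T)$, up to $\Wy$. We normalize it by a twist with $|\det|^{it}$.

Let $\mu\in\Wy\mu_{\tau_0}$ satisfy $\Im\mu_{\iota,i}=\Im\mu_{\bar\iota,i}$. Up to $o(T)$, the imaginary parts of the coordinates of $\lambda_j$ are $T(\zeta_{\iota,i}-E(\zeta)/\kappa)$, after a permutation of $\zeta$. By \eqref{eq:star}, either $m\geq2$ or $F$ has at least two archimedean places. So these linear forms in $\zeta$ are non-zero. So are the forms giving the differences of coordinates of $\lambda_j$, or of $\lambda'_j$, at one embedding.

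Choose $\zeta$ so that none of these finitely many forms vanishes, and take $T$ large. Then for every such $\mu$ the parameters $\lambda_j$ and $\lambda_j'$ are regular, and
\begin{equation}\label{eq:large}
\text{all $|\Im\lambda_{j,\iota,i}|$ are large in terms of $\pi$.}
\end{equation}
This avoids all zeros and poles of $\gamma_\infty$, and proves (i).

\subsection{The functionals $J_{\tau_0}^{\lambda_j}$ are non-zero}
A Bessel distribution does not vanish on the open Bruhat cell \cite[Proposition 2.10]{Sha}. On that cell $J_{\tau_0}$ is given by a distribution $\mathbf j(t)$ on the diagonal torus of $L_\infty$, which we normalize by the square root of the modular character.

Repeat the first step of Lemma \ref{le:algebra} with the Borel subgroup. It shows that $P\in Z(\lf)$ acts on such distributions by an operator
\begin{equation}\label{eq:toda}
P(\partial)+\sum_{\beta}t^\beta P_\beta(\partial),\qquad\deg P_\beta<\deg P,
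\end{equation}
where $\beta$ runs over non-zero sums of simple roots of $L$. It also shows that $\mathbf j$ satisfies the quantum Toda equations for $G$. These have the same shape, with $P$ invariant under $\Wy$ and with the simple roots of $G$. The quadratic operator at $\iota$ is $\sum_i\partial_{\iota,i}^2+\sum_\beta c_\beta t^\beta$, summed over the simple roots at $\iota$, and all $c_\beta$ are non-zero.

The Toda equations form a system of rank $|\Wy|$ with regular singularities along $t^\beta=0$ and exponents $\Wy\mu_{\tau_0}$; see \cite{Has}. By regularity no two exponents differ by a sum of roots. So on a component where it is non-zero, $\mathbf j$ is a convergent series
$$\mathbf j(t)=\sum_{\mu\in\Wy\mu_{\tau_0}}\sum_\beta c(\mu,\beta)t^{\mu+\beta}$$
over sums $\beta$ of simple roots, and $c(\mu,0)\neq0$ for some $\mu$. We fix this $\mu$. Since $\mathbf j$ is single-valued, $\mu_{\iota,i}-\mu_{\bar\iota,i}\in\mathbb Z$. The parameter $\alpha$ is a simple root. By the quadratic equation at $\iota_0$, if $c(\mu,j\alpha)=0$ then $c(\mu,(j-1)\alpha)=0$. Hence $c(\mu,j\alpha)\neq0$ for all $j$.

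Let $P$ be as in Lemma \ref{le:asymp} for $\lambda_j$. The root $\alpha$ is not a root of $L$, so by \eqref{eq:toda} the coefficient of $t^{\mu+j\alpha}$ in $P\mathbf j$ is $c(\mu,j\alpha)\neq0$. Under $h\mapsto yh$ this monomial has degree $E(\mu)+j=\rho$. So for some $\Phi_0$ compactly supported in the open cell, the convergent expansion of $J_{\tau_0}((P\Phi_0)_y)$ in powers of $y$ has a non-zero term $y^\rho$. Comparing with \eqref{eq:asymp}, we see that $J_{\tau_0}^{\lambda_j}$ is non-zero on $\Sc(L_\infty)$.

\subsection{Construction of the dual pair}
At an archimedean place we have $\gamma(\pi\times\sigma)=\prod_{a=1}^{2k}\gamma(\sigma\times\chi_a)$ for some characters $\chi_a$, by the subrepresentation theorem and multiplicativity. Let $\chi$ be one of them, let $\vartheta_0\in C_c^\infty(H_v)$, and let $B'$ be large in terms of $B$. On $m\times m$ matrices put
$$\varphi=\det(\partial)^{B'}\big(\det{}^{B'}\cdot\vartheta_0\,\chi^{-1}(\det)\,|\det|^{-m/2}\big),$$
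using holomorphic derivatives at a complex place. Define
$$\vartheta(g)=\varphi(g)\chi(\det g)|\det g|^{m/2},\qquad\vartheta'(g)=\widehat\varphi(g^{-1})\chi(\det g)|\det g|^{-m/2}.$$
The Fourier transform $\widehat\varphi$ is $\det^{B'}$ times a Schwartz function. So all invariant derivatives of $\vartheta'$ are $O(\|g\|^{-B'+O(1)})$. The Godement--Jacquet functional equation \cite{GJ} gives
$$\sigma(\vartheta')=\gamma(\sigma\times\chi)\,\sigma(\vartheta)$$
for irreducible unitary $\sigma$. By Capelli's identity $\vartheta=P_\chi\vartheta_0$ for a central element $P_\chi$. It is a product of linear factors $\pm\lambda_{\iota,i}+c$, with $\Im c$ bounded in terms of $\chi$ alone. Thus $P_\chi(\lambda_j)\neq0$ by \eqref{eq:large}.

Take $\Phi_0\in\Sc(L_\infty)$ with $J^{\lambda_j}_{\tau_0}(\Phi_0)\neq0$. Convolve it in the variable $h$ with the functions $\vartheta$, for all archimedean places and all $\chi_a$, and call the result $\Phi$. Let $\Psi$ be its convolution with the $\vartheta'$, in the same order, and put
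$$\Phi'(h,c)=\omega_\pi(c)^{-1}\Psi((-1)^k\theta h,c).$$
Then $(\Phi,\Phi')$ is a dual pair in $\Sc^B$. As the $\vartheta_0$ tend to the Dirac mass,
$$J^{\lambda_j}_{\tau_0}(\Phi)\to J^{\lambda_j}_{\tau_0}(\Phi_0)\prod_\chi P_\chi(\lambda_j)\neq0.$$
Finally, project $\Phi$ and $\Phi''$ to a $K$-type on which the functional is still non-zero. This proves (ii) and completes the proof of Proposition \ref{prop:aux}.\qed

\end{document}
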